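\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}^3}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ptl}{\partial}

\title{Exact solution of the three-anyon problem.\\
A cubic integral of motion and the quantisation conditions for the nonlinear states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For three ideal anyons in a harmonic trap, the known exact solutions have energies linear in the statistics parameter. The other states, among them the ground state near Fermi statistics, have been studied numerically and perturbatively. We prove that the problem is quantum integrable for every value of the statistics parameter: a symmetrised product of the three shifted pair angular momenta commutes with the Hamiltonian and completes a set of commuting observables with simple joint spectrum. We then determine the whole spectrum. Besides the linear levels, it consists exactly of the common zeros of two explicit entire functions, both obtained from one three-term recurrence. The eigenfunctions are geometrically convergent series of hypergeometric functions.
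\end{abstract}

\section{Introduction}

This work is concerned with the quantum mechanics of three ideal anyons (identical particles in the plane whose wave function acquires a phase $e^{i\pi\alpha}$ under an exchange) in a harmonic trap. The two-body problem was solved when these particles were introduced \cite{LM,Wilczek}. The three-body problem was raised by Wu \cite{Wu} in 1984, and only part of its spectrum has been found exactly.

Reviews can be found in \cite{Myrheim,DMV,Lundholm}. The explicit eigenfunctions \cite{Wu,Chou,DLST} have energies of the form $\text{integer}\pm3\alpha$, and are called \emph{linear}. The remaining, \emph{nonlinear}, states have been computed numerically \cite{SVZ,MLBB} and in perturbation theory \cite{KM}, and Sen \cite{Sen} found a supersymmetry that relates $\alpha$ to $1-\alpha$. The closest work to ours is that of Mashkevich, Myrheim, Olaussen and Rietman \cite{MMOR1,MMOR2}, who separate variables about the equilateral configuration. In their coordinates the condition for a pair exchange does not separate, and they solve it by discretisation. It has been argued that the system is not integrable but only pseudo-integrable \cite{DM,DMV}. Recent papers still list the few-anyon spectrum as unknown \cite{KLNORS} and treat the nonlinear states numerically \cite{PTS}.

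Our aim is to solve the problem for all states and all $\alpha$. Let $\ell_1,\ell_2,\ell_3$ be the relative angular momenta of the three pairs. Although these operators are not conserved, we show in Theorem~\ref{th:int} that the symmetrised product of the three operators $\ell_i+1-\alpha$ is conserved, and that it removes all remaining degeneracy. In Theorem~\ref{th:spec} we give necessary and sufficient quantisation conditions for the joint eigenvalues. They are two equations in two unknowns, which can be written with continued fractions. The solution is therefore exact in the sense in which this is said of Lam\'e's equation or of the Rabi model \cite{Braak}. To our knowledge, both the integral and the quantisation conditions are new.

The proof uses two classical tools. One is the theory of minimal solutions of three-term recurrences \cite{Gautschi}. The other is the evaluation of a periodic determinant by Liouville's theorem, which goes back to Hill \cite[\S19.42]{WW}, and has been applied to Wronskians of three-term difference equations for the Toda chain \cite{PG} and for the quarter-plane \cite[Appendix C.1]{AS}.

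Section~\ref{sec:form} sets up the problem and states the results. In Section~\ref{sec:tri} we show that the new operator is tridiagonal near a two-body collision, which gives integrability. The eigenvalue problem is reduced to a local formulation in Section~\ref{sec:local}. The quantisation conditions are shown to be necessary in Section~\ref{sec:min} and sufficient in Section~\ref{sec:suff}. Section~\ref{sec:interp} compares them with known numerical results. The proofs of three technical lemmas are given in the appendices.

\section{Problem formulation}\label{sec:form}

\subsection{The angular problem and the linear states}

By periodicity in $\alpha$ and complex conjugation, and since bosons and fermions are elementary, it is enough to consider $0<\alpha<1$. We write $\N=\{0,1,2,\dots\}$. Let $z_1,z_2,z_3\in\C$ be the positions of the particles. We remove the centre of mass and put
\[
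z=\frac{z_1-z_2}{\sqrt2},\qquad w=\frac{z_1+z_2-2z_3}{\sqrt6},\qquad
\rho^2=|z|^2+|w|^2,\qquad V=z(3w^2-z^2).
\]
The three pair separations, divided by $\sqrt2$, are $z$ and $(-z\pm\sqrt3w)/2$. The permutation group $\mathfrak S_3$ acts on $(z,w)$ by real orthogonal matrices. A multivalued function $\Psi$ on $\cX=\{V\ne0\}\subset\C^2$ is called \emph{anyonic} if
\begin{equation}\label{eq:any}
\Psi=(V/|V|)^\alpha\,\phi,\qquad \phi\ \text{single-valued and $\mathfrak S_3$-invariant}.
\end{equation}
Differential operators act on its branches. As usual for ideal anyons \cite{Lundholm}, the Hamiltonian $H$ is the Friedrichs extension of $\frac12(-\Delta+\rho^2)$ from smooth anyonic functions with compact support in $\cX$. Let $\Lambda$ be defined in the same way from $-\Delta_{\Sp}$ on the sphere $\rho=1$. Both operators have compact resolvent, by the diamagnetic inequality. Both commute with the angular momentum $\mathsf M=z\ptl_z+w\ptl_w-\bar z\ptl_{\bar z}-\bar w\ptl_{\bar w}$, whose eigenvalues are
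\[
M=L+3\alpha,\qquad L\in\Z .
\]

For $\mu\ge0$, let $\cE(L,\mu)$ be the finite-dimensional space on which $\mathsf M=M$ and $\Lambda=\mu(\mu+2)$. We extend its elements to harmonic functions on $\cX$, homogeneous of degree $\mu$. Separation of the radial variable gives a complete system of eigenfunctions and energies of $H$:
\begin{equation}\label{eq:energy}
\mathcal L_\nu^{(\mu+1)}(\rho^2)\,e^{-\rho^2/2}\,\Psi,\qquad E=\mu+2+2\nu,\qquad \Psi\in\cE(L,\mu),\quad\nu\in\N,
\end{equation}
where $\mathcal L$ is a Laguerre polynomial. The problem is thus to find the spaces $\cE(L,\mu)$.

An element of $\cE(L,\mu)$ has degree $p$ in $(z,w)$ and degree $q$ in $(\bar z,\bar w)$, where
\[
p=\tfrac12(\mu+M),\qquad q=\tfrac12(\mu-M).
\]
We say that it has \emph{bidegree} $(p,q)$, write $\Psi=w^p\bar w^qF(t,\bar t)$ with $t=z/w$, and call $F$ the \emph{profile} of $\Psi$. The collisions are at $t=0,\pm\sqrt3$, and Laplace's equation becomes
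\begin{equation}\label{eq:lap}
\ptl_t\ptl_{\bar t}F+(p-t\ptl_t)(q-\bar t\ptl_{\bar t})F=0 .
\end{equation}
Its separated solutions that are bounded at $t=0$ are the \emph{modes}
\begin{equation}\label{eq:modes}
e_m=t^m\,{}_2F_1(m-p,-q;m+1;-t\bar t),\qquad
e_{-m}=\bar t^{\,m}\,{}_2F_1(m-q,-p;m+1;-t\bar t),\qquad m\ge0 .
\end{equation}
The next two lemmas are proved in Appendix~\ref{app:A}.

\begin{lemma}\label{lem:exp}
If $\cE(L,\mu)\ne0$, then $\mu\ge|M|$. If $\mu\ge|M|$, a harmonic anyonic function $\Psi$ of bidegree $(p,q)$ belongs to $\cE(L,\mu)$ if and only if
\begin{equation}\label{eq:exp}
F=\sum_{m\in\alpha+2\Z}a_me_m\quad(0<|t|<\sqrt3),\qquad \limsup_{|m|\to\infty}|a_m|^{1/|m|}\le3^{-1/2}.
\end{equation}
Such series can be differentiated term by term. On $\Sp$, at distance $h$ from the collision set, the derivatives of order $n$ of $\Psi\in\cE(L,\mu)$ are $O(h^{\alpha-n})$.
\end{lemma}

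Following \cite{Sen,MMOR2}, the linear states are conveniently written with the operators
\[
Y=z\ptl_{\bar w}-w\ptl_{\bar z},\qquad Y^*=\bar w\ptl_z-\bar z\ptl_w .
\]
If $Q(z,w)\neq0$ is a homogeneous $\mathfrak S_3$-invariant polynomial of degree $d$, they are
\begin{align}
&(Y^*)^q\,(V^{\alpha+q}Q),&& q\in\N,&&\mu=3\alpha+3q+d,&&L=q+d,\label{eq:lin1}\\
&Y^p\,(\bar V^{2-\alpha+p}\bar Q),&& p\in\N,&&\mu=6-3\alpha+3p+d,&&L=-6-p-d.\label{eq:lin2}
\end{align}

\begin{lemma}\label{lem:lin}
The functions \eqref{eq:lin1} are exactly the non-zero elements of the spaces $\cE(L,\mu)$ whose expansion \eqref{eq:exp} contains only modes with $m>0$. The same holds for \eqref{eq:lin2} and $m<0$.
\end{lemma}

We denote by $\cE_{\rm lin}(L,\mu)$ the subspace formed by the linear states. At most one of the two families contributes to it, since the first has $L\ge0$ and the second has $L\le-6$.

\subsection{The cubic integral and the quantisation conditions}

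Let $\ell_1=z\ptl_z-\bar z\ptl_{\bar z}$, and let $\ell_2,\ell_3$ be its conjugates under the cyclic permutations. Define
\begin{equation}\label{eq:I}
K_i=\ell_i+1-\alpha,\qquad I=\frac89\sum_{\sigma\in\mathfrak S_3}K_{\sigma(1)}K_{\sigma(2)}K_{\sigma(3)} .
\end{equation}

\begin{theorem}\label{th:int}
The operator $I$ preserves $\cE(L,\mu)$ and $\cE_{\rm lin}(L,\mu)$. On $\cE(L,\mu)$ it is Hermitian and has simple eigenvalues. Hence $I$ is essentially self-adjoint on the span of the functions \eqref{eq:energy}, and $H,\Lambda,\mathsf M,I$ are commuting self-adjoint operators with simple joint spectrum.
\end{theorem}

It remains to solve the \emph{joint eigenvalue problem}
\[
\textbf{JEP}:\quad\text{find $(L,\mu,\eps)$ and $0\ne\Psi\in\cE(L,\mu)$ such that $I\Psi=\eps\Psi$.}
\]
Introduce the parameters
\begin{equation}\label{eq:c}
c=\frac M2+1-\alpha=\frac{L+\alpha}2+1,\qquad \lambda=\frac{\mu+1}2,
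\end{equation}
and the polynomials
\begin{align}
D(k)&=\tfrac{10}3k^3-12ck^2+\bigl(14c^2-2\lambda^2+\tfrac76\bigr)k-\tfrac23c,\label{eq:D}\\
B(j)&=j^2\bigl((j-c-\tfrac12)^2-\lambda^2\bigr)\bigl((j-c+\tfrac12)^2-\lambda^2\bigr).\label{eq:B}
\end{align}
Define $P_r=P_r(c,\lambda,\eps)$ by $P_{-1}=0$, $P_0=1$ and
\begin{equation}\label{eq:P}
P_{r+1}=\bigl(D(2r+1)-\eps\bigr)P_r-B(2r)P_{r-1}.
\end{equation}
We shall see in Lemma~\ref{lem:R} that
\begin{equation}\label{eq:G}
G(c,\lambda,\eps)=\lim_{r\to\infty}\frac{P_r(c,\lambda,\eps)}{24^r\,\Gamma(r+\frac12-\frac23c)^3}
\end{equation}
exists and is entire in its three arguments. Finally, with the usual Pochhammer symbol, put
\begin{equation}\label{eq:Fpm}
F_+=\sum_{r\ge0}\frac{P_r(c,\lambda,\eps)}{2^r\,r!\,(1+\alpha)_{2r}}\,e_{\alpha+2r},\qquad
F_-=\sum_{r\ge0}\frac{P_r(-c,\lambda,-\eps)}{2^r\,r!\,(3-\alpha)_{2r}}\,e_{\alpha-2-2r}.
\end{equation}

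\begin{theorem}\label{th:spec}
Let $0<\alpha<1$, $L\in\Z$, $\mu\ge|L+3\alpha|$ and $\eps\in\R$. Then $\eps$ is an eigenvalue of $I$ on $\cE(L,\mu)$ if and only if it is an eigenvalue on $\cE_{\rm lin}(L,\mu)$, or
\begin{equation}\label{eq:QC}
G(c,\lambda,\eps)=0\qquad\text{and}\qquad G(-c,\lambda,-\eps)=0 .
\end{equation}
If \eqref{eq:QC} holds, the series \eqref{eq:Fpm} converge for $|t|<\sqrt3$, and the eigenfunction has the profile $A_+F_++A_-F_-$. The ratio $A_+:A_-$ is determined by the linear condition \ref{LF3} below.
\end{theorem}

Together with \eqref{eq:energy}, the two theorems give the spectrum of $H$ with its multiplicities: $\dim\cE(L,\mu)$ is the number of distinct values $\eps$ in Theorem~\ref{th:spec}. The series describe the eigenfunction everywhere, since $|t|\le1$ when the particles $1$ and $2$ form the closest pair.

\section{Solution of the joint eigenvalue problem}

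\subsection{The integral near a two-body collision}\label{sec:tri}

Put $K=K_1$ and
\[
J_+=z\ptl_w-\bar w\ptl_{\bar z},\qquad J_-=w\ptl_z-\bar z\ptl_{\bar w}.
\]
These operators commute with $\Delta$, $\rho$ and $\mathsf M$, preserve the bidegree, and satisfy $[K,J_\pm]=\pm J_\pm$.

\begin{proposition}\label{prop:tri}
On (locally defined) harmonic functions of bidegree $(p,q)$,
\begin{equation}\label{eq:tri}
I=D(K)-J_+^2(K+1)-J_-^2(K-1).
\end{equation}
\end{proposition}

\begin{proof}
Using $\ptl_z\ptl_{\bar z}=-\ptl_w\ptl_{\bar w}$, one finds
\[
J_-J_+=(w\ptl_w+\bar z\ptl_{\bar z})(z\ptl_z+\bar w\ptl_{\bar w}+1)=(p-\ell_1)(q+\ell_1+1),
\]
and similarly $J_+J_-=(p-\ell_1+1)(q+\ell_1)$. In the notation \eqref{eq:c},
\begin{equation}\label{eq:cas}
J_\mp J_\pm=\lambda^2-(K-c\pm\tfrac12)^2 .
\end{equation}
Let $J=J_++J_-$. A rotation of $(z,w)$ through an angle $\theta$ turns $\ell_1$ into $\ell_1\cos^2\theta+(\mathsf M-\ell_1)\sin^2\theta+J\sin\theta\cos\theta$. Taking $\theta=\pm2\pi/3$ gives $K_{2,3}=\frac12(3c-K)\mp\frac{\sqrt3}4J$. Since \eqref{eq:I} is symmetric and trilinear in the $K_i$,
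\[
I=\tfrac43K(3c-K)^2-\tfrac13(KJ^2+JKJ+J^2K).
\]
Moving $K$ to the right, we obtain
\[
\tfrac13(KJ^2+JKJ+J^2K)=J_+^2(K+1)+J_-^2(K-1)+J_-J_+(K+\tfrac13)+J_+J_-(K-\tfrac13).
\]
By \eqref{eq:cas}, the terms of $I$ that commute with $K$ add up to
\[
\tfrac43K(3c-K)^2+2K\bigl((K-c)^2-\lambda^2+\tfrac14\bigr)+\tfrac23(K-c)=D(K).\qedhere
\]
\end{proof}

On profiles, $J_+=t(p-t\ptl_t)-\ptl_{\bar t}$ and $J_-=\ptl_t-\bar t(q-\bar t\ptl_{\bar t})$. For $m\ge0$, a solution of \eqref{eq:lap} that is $t^m$ or $\bar t^{\,m}$ times a power series in $t\bar t$ is determined by its leading coefficient. Therefore
\begin{equation}\label{eq:ladder}
\begin{aligned}
J_-e_{m+1}&=(m+1)e_m,& J_+e_m&=\frac{(p-m)(q+m+1)}{m+1}\,e_{m+1},\\
J_+e_{-m-1}&=-(m+1)e_{-m},\qquad& J_-e_{-m}&=-\frac{(q-m)(p+m+1)}{m+1}\,e_{-m-1},
\end{aligned}\qquad m\ge0 .
\end{equation}
On the mode $e_m$ with $m\in\alpha+2\Z$, the operator $K$ takes the odd integer value $k=m+1-\alpha$. By \eqref{eq:ladder}, $J_\pm^2e_m$ is a multiple of $e_{m\pm2}$, with two exceptions: $J_-^2e_\alpha$ and $J_+^2e_{\alpha-2}$ are unbounded at $t=0$. These two modes have $k=1$ and $k=-1$ respectively, so \emph{the singular terms are cancelled by the factors $K\mp1$ in \eqref{eq:tri}}.

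It follows that $I$ preserves the class of series \eqref{eq:exp}. Writing $x(k)=a_m$, the equation $I\Psi=\eps\Psi$ becomes the recurrence
\begin{equation}\label{eq:rec}
\bigl(D(k)-\eps\bigr)x(k)=u(k+1)\,x(k+2)+v(k-1)\,x(k-2).
\end{equation}
Here $v(j)$ is the coefficient with which $J_+^2(K+1)$ takes the mode with $K=j-1$ to the mode with $K=j+1$, and $u(j)$ is the coefficient with which $J_-^2(K-1)$ takes it back. By \eqref{eq:cas} and \eqref{eq:ladder},
\begin{equation}\label{eq:uv}
u(j)v(j)=B(j),\qquad |u(j)|\sim|v(j)|\sim|j|^3\quad(|j|\to\infty).
\end{equation}
Moreover $u(0)=v(0)=0$, while for $r\ge1$
\[
u(2r)=2r(\alpha+2r)(\alpha+2r-1),\qquad v(-2r)=-2r(2-\alpha+2r)(1-\alpha+2r).
\]
The recurrence thus splits into the two halves $k\ge1$ and $k\le-1$, and each half can be solved outwards from its first term. Note that
\begin{equation}\label{eq:sym}
D(-k;c)=-D(k;-c),\qquad B(-j;c)=B(j;-c).
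\end{equation}
Comparing with \eqref{eq:P}, we find that the general formal solution is
\begin{equation}\label{eq:formal}
F=x(1)F_++x(-1)F_- .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:int}]
Permutations of the particles permute the $\ell_i$, so $I$ maps anyonic functions to anyonic functions. It preserves harmonicity, the bidegree and the form \eqref{eq:exp}, and it does not mix the modes $m>0$ with the modes $m<0$. By Lemmas~\ref{lem:exp} and~\ref{lem:lin}, it preserves $\cE(L,\mu)$ and $\cE_{\rm lin}(L,\mu)$.

The $K_i$ are formally symmetric on $\Sp$, and hence so is $I$. Let $\Psi,\Phi\in\cE(L,\mu)$. Let $\chi_h$ be a smooth cut-off that vanishes within distance $h$ of the collision set, equals $1$ beyond distance $2h$, and has derivatives of order $n$ of size $O(h^{-n})$. Then $\langle I(\chi_h\Psi),\Phi\rangle=\langle\chi_h\Psi,I\Phi\rangle$. The vector field $\ell_i$ vanishes on the $i$th collision line, so the third-order coefficients of $I$ are $O(h)$ on the support of $\nabla\chi_h$. By Lemma~\ref{lem:exp}, we have $[I,\chi_h]\Psi=O(h^{\alpha-2})$ and $\Phi=O(h^\alpha)$ on this set, whose volume is $O(h^2)$. The commutator therefore contributes $O(h^{2\alpha})$, and letting $h\to0$ gives $\langle I\Psi,\Phi\rangle=\langle\Psi,I\Phi\rangle$.

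By \eqref{eq:formal}, an eigenspace of $I$ in $\cE(L,\mu)$ has dimension at most two. If it had dimension two, both $F_+$ and $F_-$ would be profiles of elements of $\cE(L,\mu)$. Lemma~\ref{lem:lin} would then give both $L\ge0$ and $L\le-6$. Hence the eigenvalues are simple. The last assertion follows from \eqref{eq:energy}, since $I$ commutes with functions of $\rho$.
\end{proof}

\subsection{The local formulation}\label{sec:local}

The expansion \eqref{eq:exp} accounts for the exchange $\sigma:z\mapsto-z$. To impose a second exchange, introduce
\[
z'=\tfrac12(z+\sqrt3w),\qquad w'=\tfrac12(w-\sqrt3z),\qquad \tau=\frac{w'}{z'},\qquad t=t(\tau)=\frac{1-\sqrt3\tau}{\sqrt3+\tau}.
\]
The exchange of the particles $1$ and $3$ is $\sigma':(z',w')\mapsto(-z',w')$. The point $\tau=0$, or $t=1/\sqrt3$, is the collinear configuration in which the particle $2$ is midway between the other two. Near this point, with principal branches, $\Psi=z'^{\,p}\bar z'^{\,q}\tilde F(\tau,\bar\tau)$, where
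\begin{equation}\label{eq:Ft}
\tilde F(\tau,\bar\tau)=\Bigl(\frac{\sqrt3+\tau}2\Bigr)^p\Bigl(\frac{\sqrt3+\bar\tau}2\Bigr)^qF\bigl(t(\tau),t(\bar\tau)\bigr).
\end{equation}

\begin{proposition}\label{prop:LF}
Let $\mu\ge|M|$. A function $F\ne0$ is the profile of a solution of \textup{\textbf{JEP}} if and only if it satisfies the following local formulation \textup{\textbf{LF}}:
\begin{enumerate}[label=\textup{LF\arabic*},leftmargin=3.5em]
\item\label{LF1} $F$ has an expansion \eqref{eq:exp};
\item\label{LF2} its coefficients satisfy \eqref{eq:rec};
\item\label{LF3} $\tilde F(-\tau,-\bar\tau)=(-1)^L\tilde F(\tau,\bar\tau)$ near $\tau=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Under \ref{LF1}, the function $\phi=(V/|V|)^{-\alpha}w^p\bar w^qF$ is single-valued, real-analytic and $\sigma$-invariant on the cone $\mathcal C=\{0<|z|<\sqrt3|w|\}$. Since $V=z'^{\,3}(1-3\tau^2)$, near the line $w'=0$ we have
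\[
\phi=|z'|^\mu e^{iL\arg z'}\Bigl(\frac{1-3\tau^2}{|1-3\tau^2|}\Bigr)^{-\alpha}\tilde F(\tau,\bar\tau).
\]
So \ref{LF3} says that $\phi\circ\sigma'=\phi$ near this line. The three conditions are therefore necessary.

Conversely, assume that they hold. The cone $\mathcal C\cap\sigma'\mathcal C$ lies over the crescent $|t|<\sqrt3$, $|t+\frac{\sqrt3}2|>\frac{\sqrt3}2$, so it is connected. By analyticity, $\phi\circ\sigma'=\phi$ on all of it. Every $g\in\mathfrak S_3$ belongs to $\{1,\sigma\}$ or to $\{1,\sigma\}\sigma'\{1,\sigma\}$. Hence $\phi(g\xi)=\phi(\xi)$ whenever $\xi$ and $g\xi$ are in $\mathcal C$. The images of $\mathcal C$ cover $\cX$, because the closest pair has $|z|\le|w|$. Thus $\phi$ extends to an invariant function on $\cX$. The function \eqref{eq:any} is then harmonic, belongs to $\cE(L,\mu)$ by Lemma~\ref{lem:exp}, and satisfies $I\Psi=\eps\Psi$ by \ref{LF2}.
\end{proof}

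\subsection{Minimal solutions of the recurrence}\label{sec:min}

We now allow $k$ to be complex. The following lemma is proved in Appendix~\ref{app:B}.

\begin{lemma}\label{lem:R}
There is a function $R(k)=R(k;c,\lambda,\eps)$, entire in all its arguments, such that
\begin{gather}
R(k)=\bigl(D(k)-\eps\bigr)R(k+2)-B(k+1)R(k+4),\label{eq:R}\\
R(k)=\frac{24^{(1-k)/2}}{\Gamma(\frac k2-\frac23c)^3}\,(1+o(1))\qquad\text{as }\max(\operatorname{Re}k,|\operatorname{Im}k|)\to+\infty .\label{eq:Ras}
\end{gather}
The limit \eqref{eq:G} exists and equals $\frac98R(1)$, and for all $r\in\N$
\begin{equation}\label{eq:RP}
R(1)=P_rR(2r+1)-B(2r)P_{r-1}R(2r+3).
\end{equation}
\end{lemma}

Put $R^\pm(k)=R(k;\pm c,\lambda,\pm\eps)$. The conditions \eqref{eq:QC} then read $R^+(1)=R^-(1)=0$.

\begin{lemma}\label{lem:decay}
Let $x$ satisfy \eqref{eq:rec} on a lattice $k_0+2\Z\subset\C$, with any coefficients obeying \eqref{eq:uv}.
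If $\limsup_{n\to\infty}|x(k_0+2n)|^{1/n}<3$, then on the whole lattice
\begin{equation}\label{eq:dec+}
x(k)R^+(k)=v(k-1)\,x(k-2)R^+(k+2).
\end{equation}
If $\limsup_{n\to\infty}|x(k_0-2n)|^{1/n}<3$, then on the whole lattice
\begin{equation}\label{eq:dec-}
x(k)R^-(-k)=-u(k+1)\,x(k+2)R^-(2-k).
\end{equation}
\end{lemma}

\begin{proof}
Let $C(k)$ be the difference of the two sides of \eqref{eq:dec+}. By \eqref{eq:rec} and \eqref{eq:R}, $C(k)=u(k+1)C(k+2)$. We iterate this $n$ times. The product of the factors $u$ is at most $8^nn!^3e^{o(n)}$ in modulus, while $|R^+(k+2n)|=24^{-n}n!^{-3}e^{o(n)}$ by \eqref{eq:Ras}. Letting $n\to\infty$ gives $C(k)=0$. The second statement follows from the first and \eqref{eq:sym}, on replacing $x(k)$, $u(j)$, $v(j)$ by $x(-k)$, $-v(-j)$, $-u(-j)$.
\end{proof}

\begin{proposition}\label{prop:conv}
The coefficients of $F_\pm$ satisfy the bound in \eqref{eq:exp} if and only if $R^\pm(1)=0$.
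\end{proposition}

\begin{proof}
Consider $F_+$. If the bound holds, \eqref{eq:dec+} at $k=1$ gives $R^+(1)=0$, since $v(0)=0$. Conversely, if $R^+(1)=0$, then \eqref{eq:RP} and \eqref{eq:Ras} give $P_r=\frac13(2r)^3(1+o(1))P_{r-1}$. Each coefficient of $F_+$ is then $\frac13+o(1)$ times the preceding one, which gives the bound. The argument for $F_-$ is the same, with \eqref{eq:dec-} at $k=-1$.
\end{proof}

By \eqref{eq:formal} and Lemma~\ref{lem:lin}, a solution of \textbf{JEP} that is not a linear state contains both $F_+$ and $F_-$. It therefore satisfies \eqref{eq:QC}. This proves the `only if' part of Theorem~\ref{th:spec}.

\subsection{Link between the quantisation conditions and the second exchange}\label{sec:suff}

Assume now that \eqref{eq:QC} holds. Every combination of $F_+$ and $F_-$ satisfies \ref{LF1} and \ref{LF2}. We have to show that a non-zero combination also satisfies \ref{LF3}, although both $\mu$ and $\eps$ have already been fixed. The reason is that the Casoratian (discrete Wronskian)
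\begin{equation}\label{eq:W}
W(j)=R^+(1+j)R^-(1-j)+B(j)R^+(3+j)R^-(3-j)
\end{equation}
can be evaluated explicitly.

\begin{proposition}\label{prop:W}
If \eqref{eq:QC} holds, then
\begin{equation}\label{eq:Wexp}
W(j)=-\frac8{9\pi^3}\,\sin^2\Bigl(\frac{\pi j}2\Bigr)\cos\Bigl(\frac{\pi j}2-2\pi c\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:R} and \eqref{eq:sym},
\begin{align*}
R^+(1+j)&=\bigl(D(j+1)-\eps\bigr)R^+(3+j)-B(j+2)R^+(5+j),\\
R^-(-1-j)&=-\bigl(D(j+1)-\eps\bigr)R^-(1-j)-B(j)R^-(3-j).
\end{align*}
Substitution in \eqref{eq:W} gives $W(j+2)=-W(j)$. As $|\operatorname{Im}j|\to\infty$, the second term of \eqref{eq:W} is $-\frac19+o(1)$ times the first, by \eqref{eq:Ras}. The reflection formula for the gamma function then gives
\begin{equation}\label{eq:Was}
W(j)=\frac8{9\pi^3}\cos^3\Bigl(\frac{\pi j}2-\frac{2\pi c}3\Bigr)(1+o(1)).
\end{equation}
Since $W$ is entire, Liouville's theorem shows that it is a linear combination of $e^{\pm i\pi j/2}$ and $e^{\pm3i\pi j/2}$. Both terms of \eqref{eq:W} are $O(j^2)$ at $j=0$, the first by \eqref{eq:QC} and the second by \eqref{eq:B}. So $W$ is $\sin^2(\pi j/2)$ times a combination of $e^{\pm i\pi j/2}$, and \eqref{eq:Was} determines the two coefficients.
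\end{proof}

The zero $j=4c+1$ of \eqref{eq:Wexp} falls on the lattice of the modes forbidden by \ref{LF3}. This is what makes the next result true.

\begin{proposition}\label{prop:suff}
If $\mu\ge|M|$ and \eqref{eq:QC} holds, a non-zero combination of $F_+$ and $F_-$ satisfies \ref{LF3}.
\end{proposition}

\begin{proof}
Some coefficients of the recurrence below vanish when $\alpha=\frac12$, $p\in\N$ or $q\in\N$. To treat all cases together, we replace $(\alpha,p,q)$ by $(\alpha+\delta,p+\delta,q-\delta)$ in \eqref{eq:modes}, \eqref{eq:I}, \eqref{eq:Fpm} and \eqref{eq:Ft}, where $\delta$ is a small complex number. The quantities $c=\frac12(p-q)+1-\alpha$ and $\lambda=\frac12(p+q+1)$ do not change, and so neither do $P_r$, $R^\pm$ and $W$. The coefficients in \eqref{eq:Fpm} change by factors of at most polynomial growth in $r$. By Proposition~\ref{prop:conv} and the estimate \eqref{eq:lim}, the functions $\tilde F_\pm$ are holomorphic in $(\tau,\bar\tau,\delta)$ near the origin, with $\tau$ and $\bar\tau$ regarded as independent. They still solve the two differential equations, because the computations of Section~\ref{sec:tri} are local and algebraic. In what follows, the letters $\alpha,p,q,M$ keep their original values.

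\emph{Step 1: the recurrence at the collinear configuration.}
The functions $\tilde F_\pm$ solve \eqref{eq:lap} in the variable $\tau$, with the deformed parameters, and are regular at $\tau=0$. Their Fourier expansions therefore have the form
\[
\tilde F_\pm=\sum_{n\in\Z}x_n^\pm\,e_n(\tau,\bar\tau).
\]
Here $x^\pm_n$ is the Taylor coefficient of $\tau^n$ if $n\ge0$, and of $\bar\tau^{-n}$ if $n\le0$. It is holomorphic in $\delta$.

Up to signs, the pair separations are $z'$ and $(-z'\pm\sqrt3w')/2$. Hence \eqref{eq:tri} and \eqref{eq:cas} also hold in the primed coordinates. The operator $K'$ takes on $e_n$ the value
\[
k=M+1-\alpha-n+\delta ,
\]
and $J'_\pm$ acts on the $e_n$ by the formulae \eqref{eq:ladder} for $J_\mp$. We keep only the indices $n\equiv L+1\pmod 2$, which are those forbidden by \ref{LF3}, and write $x^\pm(k)=x_n^\pm$. Both sequences satisfy the same recurrence \eqref{eq:rec} on the lattice $2\alpha+\delta+2\Z$. Its coefficients $u,v$ differ from those of Section~\ref{sec:tri}, but they obey \eqref{eq:uv} and are polynomials in $\delta$. We must show that $x^+$ and $x^-$ are linearly dependent at $\delta=0$.

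\emph{Step 2: one-sided decay.}
Put $\tau=0$ and let $|\bar\tau|<\sqrt3$. Then $t=1/\sqrt3$, and $1+t\bar t=4/(3+\sqrt3\bar\tau)$ has positive real part. The modes in $F_+$ depend on $\bar t$ only through $t\bar t$. By \eqref{eq:lim}, $\tilde F_+(0,\bar\tau)$ is thus holomorphic in the whole disc $|\bar\tau|<\sqrt3$. Hence $x^+(k)$ decays geometrically as $\operatorname{Re}k\to+\infty$, and satisfies \eqref{eq:dec+}. If $q\in\N$ and $\delta=0$, the hypergeometric series in $F_+$ terminate, and $\tilde F_+(0,\bar\tau)$ is a polynomial of degree at most $q$.

In the same way, $\tilde F_-(\tau,0)$ is holomorphic for $|\tau|<\sqrt3$, so $x^-$ satisfies \eqref{eq:dec-}. If $p\in\N$ and $\delta=0$, it is a polynomial of degree at most $p$.

We order the lattice by real part, and fix two lattice points $k_-<k_+$ by fixing their indices $n$. We take them so far out that, at $\delta=0$, we have $R^+(k_++2)\ne0$, $R^-(2-k_-)\ne0$, and
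\begin{equation}\label{eq:vanish}
x^+(k_+)=0\ \text{ if }q\in\N,\qquad x^-(k_-)=0\ \text{ if }p\in\N .
\end{equation}

\emph{Step 3: the minors.}
Let $j$ run over the midpoints between consecutive lattice points, so that $j=M+1-\alpha-n+\delta$ with $n\equiv L\pmod2$. Then $j\in2\alpha+1+\delta+2\Z$, and
\begin{equation}\label{eq:Bfac}
B(j)=j^2\,(p-n+\delta)(p+1-n+\delta)\,(q+n-\delta)(q+1+n-\delta).
\end{equation}
For small $\delta\ne0$, this does not vanish for $k_-<j<k_+$. For $k_-\le k\le k_+$, put
\[
\gamma^+(k)=\frac{x^+(k_+)}{R^+(k_++2)\prod_{k<j<k_+}v(j)},\qquad
\gamma^-(k)=\frac{x^-(k_-)}{R^-(2-k_-)\prod_{k_-<j<k}(-u(j))}.
\]
In this range
\[
x^+(k)=\gamma^+(k)R^+(k+2),\qquad x^-(k)=\gamma^-(k)R^-(2-k).
\]
Indeed, the right-hand sides solve \eqref{eq:rec} by \eqref{eq:R}. By \eqref{eq:dec+} and \eqref{eq:dec-}, the first equality holds at $k_+$ and $k_+-2$, and the second holds at $k_-$ and $k_-+2$.

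It follows that, for $k_-\le k'<k\le k_+$,
\begin{equation}\label{eq:minor}
\mathcal D(k,k'):=x^-(k)x^+(k')-x^-(k')x^+(k)=\gamma^-(k)\,\gamma^+(k')\,W(k'+1)\,\Theta,
\end{equation}
where $\Theta$ is a polynomial in $\delta$. For $k=k'+2$, this is \eqref{eq:W}, with $\Theta=1$. The general case follows by induction, since $y(k)=\mathcal D(k,k')\prod_{k_-<j<k}(-u(j))$ vanishes at $k'$ and satisfies $y(k+2)=-(D(k)-\eps)y(k)-B(k-1)y(k-2)$. Since $uv=B$, we can clear the denominators in \eqref{eq:minor} to get
\begin{equation}\label{eq:count}
\mathcal D(k,k')\prod_{k_-<j<k_+}B(j)=x^+(k_+)\,x^-(k_-)\,W(k'+1)\,Z(\delta),
\end{equation}
with $Z$ holomorphic at $\delta=0$.

\emph{Step 4: orders of vanishing at $\delta=0$.}
Let
\[
N=2\cdot\mathbf 1_{\alpha=1/2}+\mathbf 1_{p\in\N}+\mathbf 1_{q\in\N}.
\]
In \eqref{eq:Bfac}, the index $n$ has fixed parity and $p,q\ge0$. Hence the product on the left of \eqref{eq:count} vanishes to order at most $N$. On the other hand, $4c=2L+2\alpha+4$, so Proposition~\ref{prop:W} gives
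\[
W(k'+1)=\pm\frac8{9\pi^3}\cos^2\Bigl(\pi\alpha+\frac{\pi\delta}2\Bigr)\sin\Bigl(\frac{\pi\delta}2\Bigr).
\]
Together with \eqref{eq:vanish}, this shows that the right-hand side of \eqref{eq:count} vanishes to order at least $N+1$. Thus $\mathcal D(k,k')=0$ at $\delta=0$. Since $k_\pm$ can be taken arbitrarily far out, $x^+$ and $x^-$ are linearly dependent.
\end{proof}

Propositions~\ref{prop:LF}, \ref{prop:conv} and~\ref{prop:suff} show that every solution of \eqref{eq:QC} with $\mu\ge|M|$ gives a solution of \textbf{JEP} with profile $A_+F_++A_-F_-$. The ratio $A_+:A_-$ is unique because the joint spectrum is simple. This completes the proof of Theorem~\ref{th:spec}.

\section{Interpretation of the solution}\label{sec:interp}

\subsection{The integral and the supersymmetry}

The operator $I$ has a simple classical meaning. Between collisions, each $\ell_i$ is conserved. A collision of the $i$th pair changes the other two, but it can only take place when $\ell_i=0$. The product $\ell_1\ell_2\ell_3$ is therefore conserved. Theorem~\ref{th:int} shows that this survives quantisation if each factor is shifted by $1-\alpha$.

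The conditions \eqref{eq:QC} depend on $L$ and $\alpha$ only through $L+\alpha$. The substitution
\[
(\alpha,L,\eps)\mapsto(1-\alpha,-L-5,-\eps)
\]
changes the sign of $c$ and interchanges the two equations. This is the form taken here by Sen's supersymmetry \cite{Sen}.

\subsection{The state connected to the fermionic ground state}

When no $B(2r)$ with $r\ge1$ vanishes, Pincherle's theorem \cite[Theorem 1.1]{Gautschi} allows one to write the equation $G(c,\lambda,\eps)=0$ as
\[
\eps=D(1)-\cfrac{B(2)}{D(3)-\eps-\cfrac{B(4)}{D(5)-\eps-\ddots}}\ .
\]
As an illustration, which plays no part in the proofs, we solved \eqref{eq:QC} for the lowest state with $L=-3$, using six levels of each continued fraction. This state has $E=5$ at $\alpha=0$ and becomes the fermionic ground state, with $E=4$, at $\alpha=1$. Table~\ref{tab} compares the results with the two finest extrapolations in \cite[Tables 2 and 3]{MMOR1}.

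\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|c|}
\hline
$\alpha$&0.2&0.4&0.6&0.8\\
\hline
$E=\mu+2$ from \eqref{eq:QC}&4.699993&4.422675&4.198066&4.051194\\
\cite{MMOR1}, fitted exponent&4.699992&4.422646&4.198076&4.051195\\
\cite{MMOR1}, fixed exponent&4.699996&4.422700&4.198059&4.051192\\
\hline
\end{tabular}
\caption{The lowest level with $L=-3$. For $\alpha=0.2$ and $0.4$, the values from \cite{MMOR1} are those of the supersymmetric partner, for which their method converges faster.}
\label{tab}
\end{table}

\section{Conclusion}

We have shown that three ideal anyons in a harmonic trap form a quantum integrable system for every value of the statistics parameter. The additional integral is of third order, and it turns the expansion about a two-body collision into a three-term recurrence. Convergence of the two halves of this expansion gives the two quantisation conditions \eqref{eq:QC}. The explicit Casoratian \eqref{eq:Wexp} then shows that the remaining exchange condition can always be met, so that these conditions have no spurious solutions in the range $\mu\ge|M|$. With the linear states, they give the complete spectrum and all the eigenfunctions.

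We do not obtain the nonlinear energies in closed form, and we have not tried to sum them to evaluate the third virial coefficient. The cancellation in \eqref{eq:tri} uses the fact that there are exactly three pairs, and we make no claim about four or more anyons.

\begin{thebibliography}{99}
\bibitem{LM} J.~M. Leinaas and J. Myrheim. On the theory of identical particles. \emph{Nuovo Cimento B}, 37:1, 1977.
\bibitem{Wilczek} F. Wilczek. Quantum mechanics of fractional-spin particles. \emph{Phys. Rev. Lett.}, 49:957, 1982.
\bibitem{Wu} Y.-S. Wu. Multiparticle quantum mechanics obeying fractional statistics. \emph{Phys. Rev. Lett.}, 53:111, 1984.
\bibitem{Myrheim} J. Myrheim. Anyons. In \emph{Topological Aspects of Low Dimensional Systems (Les Houches LXIX)}. Springer, 1999.
\bibitem{DMV} G. Date, M.~V.~N. Murthy and R. Vathsan. Classical and quantum mechanics of anyons. arXiv:cond-mat/0302019, 2003.
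\bibitem{Lundholm} D. Lundholm. Properties of 2D anyon gas. arXiv:2303.09544, 2023.
\bibitem{Chou} C. Chou. Multianyon spectra and wave functions. \emph{Phys. Rev. D}, 44:2533, 1991; erratum 45:1433, 1992.
\bibitem{DLST} G. Dunne, A. Lerda, S. Sciuto and C.~A. Trugenberger. Exact multi-anyon wave functions in a magnetic field. \emph{Nucl. Phys. B}, 370:601, 1992.
\bibitem{SVZ} M. Sporre, J.~J.~M. Verbaarschot and I. Zahed. Numerical solution of the three-anyon problem. \emph{Phys. Rev. Lett.}, 67:1813, 1991.
\bibitem{MLBB} M.~V.~N. Murthy, J. Law, M. Brack and R.~K. Bhaduri. Quantum spectrum of three anyons in an oscillator potential. \emph{Phys. Rev. Lett.}, 67:1817, 1991.
\bibitem{KM} A. Khare and J. McCabe. Perturbative ground state energy of three anyons in a harmonic potential. \emph{Phys. Lett. B}, 269:330, 1991.
\bibitem{Sen} D. Sen. Spectrum of three anyons in a harmonic potential and the third virial coefficient. \emph{Phys. Rev. Lett.}, 68:2977, 1992.
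\bibitem{MMOR1} S. Mashkevich, J. Myrheim, K. Olaussen and R. Rietman. Solution of the three-anyon problem. arXiv:hep-th/9412119; published version in \emph{Phys. Lett. B}, 348:473, 1995. Table numbers refer to the preprint.
\bibitem{MMOR2} S. Mashkevich, J. Myrheim, K. Olaussen and R. Rietman. Anyon trajectories and the systematics of the three-anyon spectrum. arXiv:hep-th/9507034, 1995.
\bibitem{DM} G. Date and M.~V.~N. Murthy. Classical dynamics of anyons and the quantum spectrum. arXiv:cond-mat/9301020, 1993.
\bibitem{KLNORS} Z. Komargodski, X. Lou, I. Nagar, D. Orlando, S. Reffert and A. Sever. Anyon crystallization by statistics. arXiv:2609.25249, 2026.
\bibitem{PTS} A. Perez Fadon, P.~M. Tam and L. Shackleton. Anyonic neural network wavefunctions. arXiv:2610.23815, 2026.
\bibitem{Braak} D. Braak. Integrability of the Rabi model. \emph{Phys. Rev. Lett.}, 107:100401, 2011.
\bibitem{Gautschi} W. Gautschi. Computational aspects of three-term recurrence relations. \emph{SIAM Rev.}, 9:24, 1967.
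\bibitem{WW} E.~T. Whittaker and G.~N. Watson. \emph{A Course of Modern Analysis}. Cambridge University Press, 4th edition, 1927.
\bibitem{PG} V. Pasquier and M. Gaudin. The periodic Toda chain and a matrix generalization of the Bessel function recursion relations. \emph{J. Phys. A}, 25:5243, 1992.
\bibitem{AS} R.~C. Assier and A.~V. Shanin. Vertex Green's functions of a quarter-plane. Links between the functional equation, additive crossing and Lam\'e functions. arXiv:2004.08700, 2020.
\end{thebibliography}

\appendix

\section{On the behaviour at two-body collisions}\label{app:A}

\subsection{Proof of Lemma~\ref{lem:exp}}

The vector fields $Y$ and $Y^*$ are tangent to $\Sp$ and formally adjoint there. The operator $Y$ changes the bidegree $(p,q)$ to $(p+1,q-1)$. On harmonic functions of bidegree $(p,q)$, the computation that gave \eqref{eq:cas} also gives
\begin{equation}\label{eq:YY}
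Y^*Y=q(p+1),\qquad YY^*=p(q+1).
\end{equation}
If such a function $\Psi$ is a limit, in the energy norm on $\Sp$, of smooth functions $\Psi_n$ vanishing near the collision set, we can pass to the limit in $\langle Y\Psi_n,Y\Psi\rangle=\langle\Psi_n,Y^*Y\Psi\rangle$, and likewise for $Y^*$. This yields
\begin{equation}\label{eq:norm}
\|Y\Psi\|^2=q(p+1)\|\Psi\|^2,\qquad\|Y^*\Psi\|^2=p(q+1)\|\Psi\|^2 .
\end{equation}
This applies to $\Psi\in\cE(L,\mu)$. Since $p+q=\mu\ge0$, it forces $p,q\ge0$ if $\Psi\ne0$. Thus $\mu\ge|M|$.

Next, for $\operatorname{Re}m>\operatorname{Re}p>-1$, Euler's integral reads
\[
{}_2F_1(m-p,-q;m+1;-\xi)=\frac{\Gamma(m+1)}{\Gamma(m-p)\Gamma(p+1)}\int_0^1s^{m-p-1}(1-s)^p(1+\xi s)^q\,ds .
\]
The function $(1+\xi s)^q$ is integrated against a complex measure of mass one. As $\operatorname{Re}m\to+\infty$ with $\operatorname{Im}m$ bounded, this measure has bounded total variation, by Stirling's formula, and concentrates at $s=1$. Hence
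\begin{equation}\label{eq:lim}
{}_2F_1(m-p,-q;m+1;-\xi)\longrightarrow(1+\xi)^q,
\end{equation}
locally uniformly in $\xi\in\C\setminus(-\infty,-1]$ and in $(p,q)$ with $\operatorname{Re}p>-1$. The same holds with $p$ and $q$ interchanged. A series \eqref{eq:exp} thus converges locally uniformly as a series of holomorphic functions of two independent variables $t,\bar t$, and can be differentiated term by term.

Let $\Psi\in\cE(L,\mu)$. For $0<|t|<\sqrt3$, its profile is multiplied by $e^{i\pi\alpha}$ when $\arg t$ increases by $\pi$. Its Fourier components in $\arg t$ therefore have orders $m\in\alpha+2\Z$, and each of them solves \eqref{eq:lap}. The radial equation has the exponents $\pm|m|\ne0$ at the origin. A component of size $|t|^{-|m|}$ has infinite energy, so each component is of the form $a_me_m$. On any circle $|t|=r<\sqrt3$, the components are bounded by $\max|F|$. With \eqref{eq:lim}, this gives the bound in \eqref{eq:exp}.

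Conversely, \eqref{eq:exp} and \eqref{eq:lim} imply $F=O(|t|^\alpha)$. By symmetry, $\Psi=O(h^\alpha)$ near the whole collision set in $\Sp$. The bounds on the derivatives follow from interior estimates for harmonic functions. With $\chi_h$ as in Section~\ref{sec:tri}, chosen invariant under $\mathfrak S_3$, the energy of $(1-\chi_h)\Psi$ is $O(h^{2\alpha})$. So $\Psi$ lies in the form domain of $\Lambda$. It satisfies the eigenvalue equation against compactly supported test functions, and hence, by density, against the whole form domain. \qed

\subsection{Proof of Lemma~\ref{lem:lin}}

Complex conjugation interchanges the two families and replaces $\alpha$ by $2-\alpha$. The argument below is valid for $0<\alpha<2$, so it is enough to treat \eqref{eq:lin1}. Note that transpositions change the signs of $V$, $Y$ and $Y^*$, and that $[\ell_1,Y]=Y$.

A function \eqref{eq:lin1} is harmonic, and it is non-zero by \eqref{eq:YY}. It equals $V^\alpha$ times an invariant polynomial in $z,w,\bar z,\bar w$. By the cut-off argument above, it lies in $\cE(L,\mu)$. The Fourier component of its profile of order $m=\alpha-2-2r$, $r\in\N$, is $O(|t|^{\alpha+2+2r})=o(|t|^{|m|})$. Hence $a_m=0$ for $m<0$.

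Conversely, let $0\ne\Psi\in\cE(L,\mu)$ contain only modes with $m>0$. Then $t^{-\alpha}F$ is real-analytic at $t=0$. So $\Psi=V^\alpha\phi_0$, where $\phi_0$ is invariant and smooth on $\C^2\setminus\{0\}$. Since $YV=0$, we have $Y^n\Psi=V^\alpha Y^n\phi_0$, and \eqref{eq:norm} applies to each of these functions:
\[
\|Y^{n+1}\Psi\|^2=(q-n)(p+n+1)\|Y^n\Psi\|^2 .
\]
This forces $q\in\N$ and $Y^{q+1}\Psi=0$. The function $\Pi=Y^q\phi_0$ is thus annihilated by $Y$ and by $\bar z\ptl_{\bar z}+\bar w\ptl_{\bar w}$. It is therefore holomorphic and homogeneous on $\C^2\setminus\{0\}$, and so it is a polynomial.

The Fourier components of $V^\alpha\Pi=Y^q\Psi$ in $\arg z$ have orders at least $\alpha+q$, so $z^q$ divides $\Pi$. Transpositions multiply $\Pi$ by $(-1)^q$. Hence $\Pi=V^qQ$ with $Q$ invariant. Finally, by \eqref{eq:YY}, $\Psi$ is a non-zero multiple of $(Y^*)^qY^q\Psi=(Y^*)^q(V^{\alpha+q}Q)$. \qed

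\section{Proof of Lemma~\ref{lem:R}}\label{app:B}

Let $S(k)=3(k-\frac43c)^3$ and $g(k)=24^{(1-k)/2}\,\Gamma(\frac k2-\frac23c)^{-3}$, so that $g(k)=S(k)g(k+2)$. Since
\[
B(k+1)=k^6+(6-4c)k^5+O(k^4),\qquad S(k+2)=3k^3+3(6-4c)k^2+O(k),
\]
we have $S(k)+B(k+1)/S(k+2)=D(k)+O(k)$. Therefore, as $|k|\to\infty$,
\[
b(k):=\frac{B(k+1)}{S(k)S(k+2)}=\frac19+O(k^{-1}),\qquad
\eta(k):=\frac{D(k)-\eps}{S(k)}-1-b(k)=O(k^{-2}),
\]
uniformly for $(c,\lambda,\eps)$ in bounded subsets of $\C^3$. With $R=gy$, equation \eqref{eq:R} becomes
\[
y(k)-y(k+2)=b(k)\bigl(y(k+2)-y(k+4)\bigr)+\eta(k)y(k+2).
\]
This is satisfied by any bounded solution of
\begin{equation}\label{eq:volt}
y(k)=1+\sum_{n\ge0}\Bigl(\sum_{i=0}^n\ \prod_{l=i}^{n-1}b(k+2l)\Bigr)\eta(k+2n)\,y(k+2n+2).
\end{equation}
The set $\Omega_T=\{k:\max(\operatorname{Re}k,|\operatorname{Im}k|)>T\}$ is mapped into itself by $k\mapsto k+2$. For large $T$, we have $|b|\le\frac12$ and $\sum_{n\ge0}|\eta(k+2n)|=O(1/T)$ on $\Omega_T$. The linear operator in \eqref{eq:volt} thus has norm $O(1/T)$ on the bounded holomorphic functions on $\Omega_T$. There is hence a unique bounded solution. It is holomorphic in $k$ and in the parameters, and $y=1+O(1/T)$ on $\Omega_T$. By uniqueness, the solutions for different $T$ agree, which proves \eqref{eq:Ras}. Equation \eqref{eq:R}, whose coefficients are polynomials, extends $R=gy$ to an entire function.

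The identity \eqref{eq:RP} is trivial for $r=0$, and follows by induction from \eqref{eq:P} and \eqref{eq:R}. With $G_r=P_r\,g(2r+1)$, it reads
\[
R(1)=G_r\,y(2r+1)-b(2r-1)\,G_{r-1}\,y(2r+3)
\]
for large $r$. Thus $G_r=R(1)+o(1)+(\frac19+o(1))G_{r-1}$, and so $G_r\to\frac98R(1)$. \qed

\end{document}
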